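\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Id}{{\bf I}}
\newcommand{\eps}{\epsilon}
\newcommand{\SB}{{\rm SB}}
\newcommand{\tr}{^{\rm T}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Av}{Av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Hydrodynamic screening and the effective viscosity\\ of semi-dilute fiber suspensions}
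\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A vanishing volume fraction $\phi$ of thin rigid fibers can multiply the viscosity of a liquid by an arbitrarily large factor. The standard description of this semi-dilute regime is a formal one, due to Batchelor and to Shaqfeh and Fredrickson. It asserts that the fibers screen one another, and that the stress per fiber is inversely proportional to $\log(1/\phi)+\log\log(1/\phi)+C$. We derive this law from the Stokes equations for random non-overlapping cylinders with an arbitrary orientation distribution. The ensembles covered include equilibrium hard rods and random sequential insertion. We obtain a single formula for the viscosity, valid from the dilute into the semi-dilute regime, with relative error $|\log\eps|^{-2}(\log|\log\eps|)^2$ in the fiber radius $\eps$, and we prove that the mean disturbance flow of a fiber is screened. The constant $C$ is computed for every orientation distribution. For isotropic and for aligned fibers it is lower, by about one, than the value usually quoted. The proof extends the variational error analysis of slender body theory by Mori, Ohm and Spirn to a random line force density built from four Poisson chaoses.
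\end{abstract}

\tableofcontents

\section{Introduction}
Suspensions of thin rigid fibers arise in papermaking, in the molding of composites and in the processing of rod-like colloids. Their rheology is unusual because a fiber disturbs the flow over a region whose size is set by its length, however small its volume. Take fibers of length $2$ and radius $\eps\ll1$, with $n$ fibers per unit volume. The volume fraction is $\phi=2\pi n\eps^2$, but the suspension is \emph{dilute} only if $n\ll1$. In the wide \emph{semi-dilute} range $1\ll n\ll1/\eps$ the fibers rarely touch, yet each one lies within a fiber length of many others. Over most of this range the stress carried by the fibers far exceeds that carried by the solvent.

Batchelor \cite{Bat71} estimated this stress for aligned fibers by means of a cell model. Shaqfeh and Fredrickson \cite{SF} then summed a class of multiple scattering diagrams for randomly placed fibers. They concluded that the flow due to each fiber is screened by the others, as in the effective medium theories of fixed fibrous beds \cite{SG,How}, and arrived at formula \eqref{SFformula} below. That formula has been compared with simulations \cite{MS} and is the usual constitutive law for semi-dilute suspensions. The cell model and the selection of diagrams are both uncontrolled approximations.

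The rigorous theory of suspensions has so far addressed a different regime. Duerinckx and Gloria \cite{DG21} constructed the effective viscosity of a random suspension by homogenization. Einstein's dilute formula is proved in \cite{HM,NS,HW,GVHo}, with particles of general shape in \cite{HW}, and its corrections are obtained in \cite{GVHi,DG23}. These works expand around the pure solvent, for particles of bounded aspect ratio, and describe a small change in viscosity. (In the review \cite{DGrev}, the word ``semi-dilute'' refers to the higher terms of this expansion.) For thin bodies, Mori, Ohm and Spirn \cite{MOS,MOS2} gave an error analysis of slender body theory for one fiber, and H\"ofer, Prange and Sueur \cite{HPS} treated a fixed number of rigid filaments. Hadr\'e and H\"ofer \cite{HH1,HH2} recently homogenized Stokes flow through periodic arrays of slender obstacles and through thin trusses. To our knowledge, not even the leading term of the semi-dilute law has been proved for a random suspension of freely moving fibers. Does the law follow from the Stokes equations, and if so, with which constant?

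In this paper we answer both questions. The starting point is the central idea of \cite{MOS}: a force per unit length, paired with a velocity that depends only on the position along the fiber, fits exactly into the energy formulation of the three-dimensional problem. The error of a slender body ansatz can then be read off from its residuals on the fiber, using a trace inequality with constant $|\log\eps|^{1/2}$ and a correction supported within distance $O(\eps)$ of the fiber. Since that correction is so localized, the argument loses nothing as the number of fibers grows. Our main task is to find line forces whose residuals are small even though the interactions are strong. As in \cite{Bat71,SF}, the problem is static, and the statistics of the fibers are prescribed.

\subsection{Fiber geometry and statistics}\label{geometry}
We work in the periodic cell $\T=(\R/L\Z)^3$, with $L$ large. A fiber is a pair $z=(x,p)\in\T\times S^2$. Its centerline is $x+sp$, $s\in I:=(-1,1)$, and it occupies the cylinder
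\[\Sigma_z=\{x+sp+y:\ |s|<1,\ y\perp p,\ |y|<\eps\}.\]
Fix a gap parameter $\beta\in(0,1]$, and let $\Sigma_z^+$ be the larger cylinder $|s|<1+\beta\eps$, $|y|<(1+\beta)\eps$. Two distinct fibers are \emph{in contact}, written $z\sim z'$, if $\Sigma_z^+\cap\Sigma_{z'}^+\ne\emptyset$. A finite set of fibers is \emph{separated} if it has no contacts.

Let $\nu$ be any probability measure on $S^2$, and put
\[d\lambda(z)=n\,dx\,d\nu(p),\qquad N=nL^3,\qquad \phi=2\pi n\eps^2,\qquad \ell=|\log\eps|.\]
We fix $\alpha\in(0,1]$ and assume throughout that
\begin{equation}\label{regime}
\phi\le\eps^\alpha,\qquad \cc:=\sup_{x\in\T,\ p\in{\rm supp}\,\nu}\lambda\{z':z'\sim(x,p)\}\le\ell^{-4}.
\end{equation}
One always has $\cc\le Cn\eps$, since the centers of the fibers of a given direction that are in contact with $z$ lie within $O(\eps)$ of a parallelogram. Thus \eqref{regime} holds for every $\nu$ if $n\le\eps^{-1}\ell^{-4}/C$. Up to the logarithmic factor, this is the whole dilute and semi-dilute range. For aligned fibers $\cc\le C\phi$, and only the first condition matters.

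Independently placed fibers occasionally overlap, and there are several ways to prevent this. We treat them together. Let $\eta,\eta'$ be independent Poisson processes of intensity $\lambda$, and let $\omega_0$ consist of those fibers of $\eta$ that are in contact with no fiber of $\eta\cup\eta'$. We call a random separated set $\omega$ \emph{well-stirred} if
\begin{equation}\label{stirred}
\omega_0\subset\omega\subset\eta .
\end{equation}
Examples are Mat\'ern's hard-core thinnings of $\eta$, and the sequential insertion of the fibers of $\eta$ with rejection of contacts. The auxiliary process $\eta'$ serves to include one more example.

\begin{lemma}\label{gibbs}
The equilibrium hard rod ensemble, that is, the law of $\eta$ conditioned to be separated, is the law of a well-stirred configuration.
\end{lemma}
We prove this in Appendix \ref{gibbs_pf}. The mean density of a well-stirred configuration lies between $(1-2\cc)n$ and $n$. At the accuracy of our results, $n$ and $\phi$ are therefore its number density and volume fraction.

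\subsection{Classical semi-dilute theory}
Let the solvent have viscosity one, and impose a mean rate of strain $E$, a symmetric trace-free matrix. The dissipation per unit volume is $2|E|^2+W$, where $W$ is a quadratic form in $E$ that determines the effective viscosity tensor. In our units, the Shaqfeh--Fredrickson law \cite{SF,MS} reads
\begin{equation}\label{SFformula}
W\approx\frac{8\pi n}{3}\,\frac{\int(p\cdot Ep)^2\,d\nu(p)}{\log(1/\phi)+\log\log(1/\phi)+C},
\end{equation}
with a constant $C$ depending on $\nu$. Batchelor's cell model gives the first term of the denominator.

To explain \eqref{SFformula}, and to state a more precise version of it, we define
\begin{equation}\label{scales}
\kappa_*=\Big(1+\frac n\ell\Big)^{1/2},\qquad \Lambda=\log\frac1{\eps\kappa_*},\qquad \kappa^2=\frac{4\pi n}{\Lambda},\qquad R_p=\frac{2\pi}{\Lambda}\big(2\Id-pp\tr\big).
\end{equation}
If the flow due to a fiber is cut off at distance $1/\kappa_*$, then $R_p$ is its drag matrix per unit length. A freely moving fiber resists only that part of the ambient velocity which it cannot follow by a rigid motion. Averaging this resistance over all fibers gives a friction force with Fourier symbol $\kappa^2B(k)$, where
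\begin{equation}\label{Bdef}
\begin{gathered}
B(k)=\int J_0(\eps|k\times q|)^2\Big(a_\parallel(k\cdot q)\,qq\tr+2a_\perp(k\cdot q)\,(\Id-qq\tr)\Big)\,d\nu(q),\\
a_\parallel=1-j_0^2,\qquad a_\perp=1-j_0^2-3j_1^2,\qquad j_0(t)=\frac{\sin t}{t},\qquad j_1=-j_0',
\end{gathered}
\end{equation}
and $J_0$ is the Bessel function. Note that $0\le B\le2\Id$. Let $P_k$ be the orthogonal projection onto $k^\perp$. The Stokes system with this friction has the \emph{screened Stokeslet}
\begin{equation}\label{Gdef}
\G(k)=\big(|k|^2\Id+\kappa^2P_kB(k)P_k\big)^{-1}P_k .
\end{equation}
The self-interaction through $\G$ of a fiber that carries the force density $sp$ is measured by
\begin{equation}\label{Lambdap}
\Lambda_p=\frac{3}{2\pi^2}\int_{\R^3}j_1(k\cdot p)^2\,J_0(\eps|k\times p|)^2\;p\cdot\G(k)p\;dk .
\end{equation}
The effective medium prediction is that such a fiber adds $4\pi(p\cdot Ep)^2/(3\Lambda_p)$ to the dissipation. All of these quantities are explicit functions of $\eps$, $n$ and $\nu$.

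\subsection{Suspension PDE formulation}
Given a separated set $\omega$, write the velocity at the point $y$ as $Ey+u_\omega(y)$, with $u_\omega$ periodic and of mean zero. With $\E(u)=\frac12(\nabla u+\nabla u\tr)$, the exact problem is
\begin{equation}\label{PDE}
\begin{aligned}
-\Delta u_\omega+\nabla\varpi=0,\quad\dive u_\omega&=0 &&\text{outside the fibers},\\
\E(u_\omega)+E&=0&&\text{in }\Sigma_z,\ z\in\omega,
\end{aligned}
\end{equation}
together with no slip, and zero total force and torque on each fiber. The weak formulation is given in Definition \ref{weak}. The mean excess dissipation per unit volume is
\[W_L=L^{-3}\,\EE\int_\T|\nabla u_\omega|^2 .\]
We are interested in its limit points as $L\to\infty$, with $\eps$ and $n$ fixed.

\begin{theorem}[Effective viscosity]\label{thm_visc}
There are $\eps_0,C>0$, depending only on $\alpha$ and $\beta$, with the following property. Let $\eps\le\eps_0$, assume \eqref{regime}, and for each $L$ let $\omega$ be well-stirred. Then $|\Lambda_p-\Lambda|\le C\log\ell$ for all $p$, and
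\begin{equation}\label{visc_est}
\limsup_{L\to\infty}\bigg|W_L-\frac{4\pi n}{3}\int\frac{(p\cdot Ep)^2}{\Lambda_p}\,d\nu(p)\bigg|\le C\,n|E|^2\,\frac{(\log\ell)^2}{\ell^3}.
\end{equation}
\end{theorem}

The main term is of order $n/\ell$, which may be small, of order one, or as large as a negative power of $\eps$.

The next theorem confirms the mechanism behind the formula. Let $U(\eta)=\EE[u_\omega\,|\,\eta]$, and define the mean disturbance caused by a fiber at $z$ to be $\bar u_z=\EE[U(\eta\cup\{z\})-U(\eta)]$. Let $u_z^{\rm scr}$ be the periodic, mean-zero flow obtained by applying $\G$ to the force per unit length $-\frac{2\pi}{\Lambda}(p\cdot Ep)\,sp$, spread uniformly around the lateral surface of $\Sigma_z$.

\begin{theorem}[Hydrodynamic screening]\label{thm_screen}
Under the assumptions of Theorem \ref{thm_visc}, for all $L\ge100\kappa_*$,
\begin{equation}\label{screen_est}
\frac1N\int\big\|\nabla(\bar u_z-u_z^{\rm scr})\big\|_{L^2(\T)}^2\,d\lambda(z)\le C|E|^2\,\frac{(\log\ell)^2}{\ell^3}.
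\end{equation}
\end{theorem}

For comparison, the unscreened flow due to the same force carries an energy of order $\ell^{-2}(p\cdot Ep)^2$ in each dyadic range of wave numbers between $1$ and $\kappa$. The estimate is thus fine enough to detect the suppression of each of these ranges.

Finally, we evaluate \eqref{visc_est} when the screening length $1/\kappa$ is much shorter than a fiber. Let $Q=\int qq\tr d\nu(q)$ be the orientation tensor, let $\gamma$ be Euler's constant, and set
\begin{align}
B_p(t)&=2\Id-Q-\nu(\{p,-p\})\Big(j_0(t)^2\,pp\tr+2\big(j_0(t)^2+3j_1(t)^2\big)(\Id-pp\tr)\Big),\label{Bp}\\
C_\nu(p)&=-2\gamma-\frac3\pi\int_\R j_1(t)^2\int p\cdot\log\big(P_eB_p(t)|_{e^\perp}\big)p\;de\,dt .\label{Cnu}
\end{align}
Here $de$ is the uniform probability measure on unit vectors $e\perp p$, and the logarithm is that of a positive operator on the plane $e^\perp$.

\begin{theorem}[Semi-dilute law]\label{thm_SF}
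Fix $\nu$ and $E$. Let $\eps\to0$, with $n=n(\eps)$ satisfying \eqref{regime} and $n/\ell\to\infty$, and let $\omega$ be well-stirred. Then every limit point $W$ of $W_L$ satisfies
\begin{equation}\label{SF_est}
W=\frac{8\pi n}{3}\int\frac{(p\cdot Ep)^2\,d\nu(p)}{\log(1/\phi)+\log\log(1/\phi)+C_\nu(p)}+o\Big(\frac n{\ell^2}\Big).
\end{equation}
For isotropic and for aligned fibers, respectively, the constant equals
\begin{equation}\label{constants}
C_{\rm iso}=\log\frac35-2\gamma\approx-1.67,\qquad
C_{\rm al}=-2\gamma-\frac6\pi\int_0^\infty j_1^2\log(1-j_0^2)\,dt\approx-0.84 .
\end{equation}
\end{theorem}

If $\nu$ has no atoms, then $B_p=2\Id-Q$, so $C_\nu$ depends on $\nu$ only through the orientation tensor.

\begin{remark}
The error in \eqref{SF_est} is small enough to determine the constant in \eqref{SFformula}. The values usually quoted from \cite{SF} for cylinders are $-0.66$ (isotropic) and $0.16$ (aligned). To within $0.01$, each exceeds the corresponding value in \eqref{constants} by $1$. Thus Theorem \ref{thm_SF} confirms the form of the law and the difference between the two cases, but not the quoted constants. We have not traced the shift to a particular step of the formal calculation. As a check on our normalization, setting $\kappa=0$ in \eqref{Lambdap} gives $\log(4/\eps)-17/6+o(1)$, in agreement with Batchelor's expansion for an isolated cylinder \cite{Bat70,Bat71}.
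\end{remark}

Section \ref{sec_wp} contains the deterministic stability estimates. In Section \ref{sec_res} we construct the line forces and bound their residuals. The construction is a truncated chaos expansion around a Fourier multiplier that already contains the mean effect of the medium. We borrow this device from the study of resolvent equations for two-dimensional stochastic dynamics \cite{LQSY,CET,CGT}. Here each chaos gains a factor $1/\ell$ in mean square, so only finitely many are needed and no series has to be summed. Section \ref{sec_err} combines stability with the residual bounds and proves the three theorems.

\section{Well-posedness and stability of the suspension PDE}\label{sec_wp}
From now on $|E|=1$, $L\ge100\kappa_*$, and $\eps$ is sufficiently small. We write $X\lesssim Y$, or $X=O(Y)$, for a bound whose constant depends only on $\alpha$ and $\beta$, and we put $\delta=(\log\ell)/\ell$. By \eqref{regime} and \eqref{scales},
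\begin{equation}\label{sizes}
\eps\kappa_*\le\eps^{\alpha/2},\qquad \frac{\alpha\ell}2\le\Lambda\le\ell,\qquad \kappa^2\lesssim\kappa_*^2\le1+\kappa^2,\qquad n\le\ell\kappa_*^2 .
\end{equation}

Let $H$ be the space of divergence-free, mean-zero fields in $H^1(\T)$, with inner product and norm
\[\langle u,v\rangle=\int_\T\nabla u:\nabla v=2\int_\T\E(u):\E(v),\qquad \|u\|^2=\langle u,u\rangle.\]
A divergence-free field supported in some $\overline{\Sigma_z^+}$ automatically has mean zero. We denote the inner product and norm of $L^2(I;\R^3)$ by $(\cdot,\cdot)$ and $|\cdot|_I$. Functions on $I$ are extended by zero, and $\hat h(t)=\int_Ih(s)e^{-ist}ds$.

\begin{definition}[Weak solution]\label{weak}
For a separated set $\omega$, let $\A(\omega)$ be the set of $u\in H$ with $\E(u)=-E$ in every $\Sigma_z$, $z\in\omega$. Define $\A_0(\omega)$ in the same way with $E$ replaced by $0$. A weak solution of \eqref{PDE} is a field $u_\omega\in\A(\omega)$ that is orthogonal to $\A_0(\omega)$.
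\end{definition}

For $z=(x,p)$, let $M_zu(s)$ be the average of $u$ over the circle of radius $\eps$ that is centered at $x+sp$ and normal to $p$. Let $\Pi_p$ be the orthogonal projection of $L^2(I;\R^3)$ onto the orthogonal complement of $\{c_0+sc_1:c_0\in\R^3,\ c_1\perp p\}$. It commutes with $R_p$, and $|(\Pi_ph)'|_I\lesssim|h'|_I$. We set
\[T_z=\Pi_pM_z,\qquad g_p(s)=-(p\cdot Ep)\,sp .\]
Since $T_z$ annihilates rigid motions and maps $y\mapsto E(y-x)$ to $-g_p$,
\begin{equation}\label{constraint}
T_zu=g_p\qquad\text{for all }u\in\A(\omega),\ z\in\omega.
\end{equation}
We often omit the subscript on $g_p$, $R_p$ and $\Pi_p$.

The adjoint $T_z^*h\in H$ is the Stokes flow driven by the force per unit length $\Pi h$, spread uniformly over each circle. This ring of Stokeslets takes the place of the Stokeslet and doublet in \cite{MOS}. For $k\in(2\pi/L)\Z^3\setminus\{0\}$, the Fourier coefficients are given by
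\begin{equation}\label{Mstar}
\int_\T M_z^*h\;e^{-ik\cdot y}dy=|k|^{-2}e^{-ik\cdot x}J_0(\eps|k\times p|)\,P_k\hat h(k\cdot p).
\end{equation}
The mean resistance of the fibers and the corresponding resolvent are the operators on $H$ given by
\begin{equation}\label{AG}
A=\int T_z^*R_pT_z\,d\lambda(z),\qquad G=(1+A)^{-1}.
\end{equation}
For a constant vector $c$, the quantity $|\Pi_q(ce^{ist})|_I^2$ equals $2a_\parallel(t)|c|^2$ if $c\parallel q$, and $2a_\perp(t)|c|^2$ if $c\perp q$. Parseval's identity in $x$ then shows that $A$ and $G$ are Fourier multipliers, with symbols
\[A(k)=\kappa^2|k|^{-2}P_kB(k)P_k,\qquad G(k)=|k|^2\G(k).\]
In particular $0\le G\le1$, and the symbol of $1-G=GA$ has norm at most $2\kappa^2/|k|^2$.

\subsection{Key inequalities and their dependence on $\eps$ and $n$}
The three lemmas of this subsection are proved in Appendix \ref{ineq_pf}. For a bounded function $b(k)\ge0$, let $[b]$ be the supremum of the operator norms of $M_{z'}\mathcal KM_z^*$ on $L^2(I)$, over all fibers $z,z'$ and all Fourier multipliers $\mathcal K$ on $H$ with $|\mathcal K(k)|\le b(k)$.

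\begin{lemma}[Trace inequalities]\label{trace}
Let $0<k_1\le k_2\le\infty$ and $k_1\le1/\eps$. Define $b_0(k)=1_{|k|\le\kappa_*}|G(k)|$ and $b_{k_1,k_2}(k)=\min(|k|/k_1,\,1,\,k_2/|k|)$. Then
\begin{equation}\label{trace_est}
[1]\lesssim\ell,\qquad [b_0+b_{k_1,k_2}]\lesssim1+\log\frac{\min(k_2,1/\eps)}{k_1}.
\end{equation}
\end{lemma}

The first bound says that $|M_zu|_I^2\lesssim\ell\|u\|^2$. It is the analogue of the trace inequality in \cite{MOS}. The second shows that screening removes the logarithm. Indeed, $|GAG(k)|\le\min(|G(k)|,|A(k)|)\lesssim b_0+b_{\kappa_*,\kappa_*}$, and hence
\begin{equation}\label{gain}
\|GT_z^*h\|^2\le\|T_z^*h\|^2\lesssim\ell\,|h|_I^2,\qquad \|A^{1/2}GT_z^*h\|^2\lesssim|h|_I^2 .
\end{equation}

\begin{lemma}[Tube inequality]\label{tube}
Let $\eps\le\rho\le1/6$, and let $\mathcal O$ be the $3\rho$-neighborhood of a segment of length $2$. Then $\int_{\mathcal O}|u|^2\lesssim\rho^2\ell\,\|u\|^2$ for all $u\in H$.
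\end{lemma}

Condition \eqref{constraint} alone does not make a fiber rigid. The next lemma bounds the cost of restoring rigidity exactly, while keeping the field divergence-free.

\begin{lemma}[Local correction]\label{lift}
Let $v\in H^1(\Sigma_z)$ be divergence-free. There is a divergence-free $w\in H_0^1(\Sigma_z^+)$, depending linearly on $v$, such that $v-w$ is a rigid motion in $\Sigma_z$ and
\begin{equation}\label{lift_est}
\eps^{-2}\|w\|_{L^2}^2+\|w\|^2\lesssim|T_zv|_I^2+\|\nabla v\|_{L^2(\Sigma_z)}^2 .
\end{equation}
\end{lemma}

\subsection{Existence, uniqueness and stability}
Apply Lemma \ref{lift} to $v(y)=-E(y-x)$ on each fiber and add the resulting fields. This shows that $\A(\omega)$ is a nonempty closed affine subspace of $H$. The weak solution therefore exists and is unique: it is the element of $\A(\omega)$ of least norm. If $\tilde\omega\subset\omega$, then $u_\omega-u_{\tilde\omega}\in\A_0(\tilde\omega)$, so
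\begin{equation}\label{mono}
\|u_\omega\|^2=\|u_{\tilde\omega}\|^2+\|u_\omega-u_{\tilde\omega}\|^2 .
\end{equation}

We compare $u_\omega$ with a slender body approximation through an identity of Prager--Synge type \cite{PS}. Given line forces $f_z$ on any finite set $\eta$ of fibers, not necessarily separated, put
\begin{equation}\label{uSB}
u^\SB=\sum_{z\in\eta}T_z^*f_z,\qquad \mathcal J=2\sum_{z\in\eta}(f_z,g_p)-\|u^\SB\|^2 .
\end{equation}
Expanding $\|u-u^\SB\|^2$ gives, for every $u\in H$,
\begin{equation}\label{identity}
\|u\|^2=\mathcal J+\|u-u^\SB\|^2+2\sum_{z\in\eta}(f_z,T_zu-g_p).
\end{equation}

We will also need to control the effect of removing one fiber. The following is in the spirit of the $\ell^1$--$\ell^2$ energy estimates of \cite{DG23}, with the dependence on $\eps$ made explicit.

\begin{lemma}[Removal of a fiber]\label{cavity}
For every separated set $\omega$,
\[\sum_{z\in\omega}|T_zu_{\omega\setminus\{z\}}-g_p|_I^2\lesssim\ell^2\|u_\omega\|^2 .\]
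\end{lemma}
\begin{proof}
Fix $z\in\omega$ and let $v=u_\omega-u_{\omega\setminus\{z\}}\in\A_0(\omega\setminus\{z\})$. Lemmas \ref{lift} and \ref{trace} give a field $w$, supported in $\overline{\Sigma_z^+}$, with $v-w\in\A_0(\omega)$ and $\|w\|^2\lesssim\ell\|v\|^2$. By the orthogonality properties of the two solutions,
\[\|v\|^2=\langle u_\omega,v\rangle=\langle u_\omega,w\rangle\lesssim\ell^{1/2}\|\nabla u_\omega\|_{L^2(\Sigma_z^+)}\|v\| .\]
By \eqref{constraint}, the term of the sum belonging to $z$ is $|T_zv|_I^2\lesssim\ell\|v\|^2\lesssim\ell^2\|\nabla u_\omega\|^2_{L^2(\Sigma_z^+)}$. The sets $\Sigma_z^+$ are disjoint, so we may sum over $z$.
\end{proof}

\section{Residual calculations}\label{sec_res}
We now choose the forces in \eqref{uSB}. They are placed on all fibers of the Poisson process $\eta$, including the few that are absent from $\omega$, because second moments can then be computed exactly.

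\subsection{Calculations for one and two fibers}
Fix a radial function $\zeta\in C_0^\infty(\R^3)$, supported in the unit ball, with $\int\zeta=1$ and $\int|y|^2\zeta=0$. Let $Z_\rho$ be convolution with $\zeta_\rho=\rho^{-3}\zeta(\cdot/\rho)$. We take $\rho=\kappa_*^{-1}\ell^{-10}\ge\eps$ and split
\[G=G^\sharp+G^\flat,\qquad G^\sharp=1-Z_\rho .\]
The free-space Stokeslet $\mathcal S$, with symbol $P_k/|k|^2$, is biharmonic away from the origin. The mean of a biharmonic function $v$ over a sphere of radius $r$ is $v+r^2\Delta v/6$, evaluated at the center. Therefore $\mathcal S-\zeta_\rho*\mathcal S$ vanishes for $|y|>\rho$. The field $G^\sharp M_z^*h$ is the convolution of the surface force with the periodization of this compactly supported kernel.

For $|k|\le\kappa_*$ we have $|G^\flat(k)|\lesssim|G(k)|+\rho|k|$. For $|k|>\kappa_*$ we have $|G^\flat(k)|\le2\kappa^2/|k|^2+|\hat\zeta(\rho k)|\lesssim(1+\rho|k|)^{-2}$. Thus $(1+\rho|k|)|G^\flat(k)|\lesssim b_0+b_{\kappa_*,1/\rho}$. Since $(M_zu)'=M_z(p\cdot\nabla u)$, Lemma \ref{trace} yields
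\begin{equation}\label{flat}
|T_{z'}G^\flat T_z^*h|_I+\rho\,|(T_{z'}G^\flat T_z^*h)'|_I\lesssim(\log\ell)\,|h|_I\qquad\text{for all }z,z'.
\end{equation}

Our first lemma measures how well the local drag $R_p$ inverts the screened self-interaction of a fiber. On the range of $\Pi_p$, define
\[S=S_p=1-T_zGT_z^*R_p .\]
This operator does not depend on $x$.

\begin{lemma}\label{self}
If $h\in H^1(I)$ and $\Pi_ph=h$, then
\begin{equation}\label{S_est}
|Sh|_I\lesssim\delta\,|h|_I+\ell^{-20}\kappa_*^{-1}|h'|_I .
\end{equation}
Moreover, there is a function $\tilde g=\tilde g_p$ in the range of $\Pi_p$ such that
\begin{equation}\label{gtilde}
|\tilde g-g|_I\lesssim\delta,\qquad|(1-S)\tilde g-g|_I\lesssim\delta^2 .
\end{equation}
\end{lemma}
\begin{proof}
Because the kernel of $G^\sharp$ has compact support, $M_zG^\sharp M_z^*$ is the same operator on $\T$ as on $\R^3$. It is the restriction to $I$ of the Fourier multiplier on $\R$ with symbol
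\[m(t)=\frac1{(2\pi)^2}\int_{p^\perp}J_0(\eps|\xi|)^2\big(1-\hat\zeta(\rho k)\big)\frac{P_k}{|k|^2}\,d\xi,\qquad k=tp+\xi .\]
The integrand is $O\big((1+\eps|\xi|)^{-1}\min(\rho^2,|\xi|^{-2})\big)$, so $|m(t)|\lesssim\ell$ for all $t$.

Let $k_0=\kappa_*\ell^{21}$, so that $1/\rho<k_0<1/\eps$, and suppose that $|t|\le k_0$. The regions $|\xi|\le k_0$ and $|\xi|\ge1/\eps$ contribute $O(\log\ell)$ and $O(1)$ to $m(t)$. Between them the integrand is $|\xi|^{-2}\big(P_\xi+O(k_0/|\xi|+\eps|\xi|)\big)$, and the angular mean of $P_\xi$ is $\frac12(\Id+pp\tr)$. Hence
\[m(t)=\frac{\Id+pp\tr}{4\pi}\log\frac1{\eps k_0}+O(\log\ell)=R_p^{-1}+O(\log\ell),\qquad|t|\le k_0 .\]
Now
\begin{equation}\label{Ssplit}
Sh=\Pi_p\big[(1-m(-i\partial_s)R_p)h\big]\big|_I-T_zG^\flat T_z^*R_ph .
\end{equation}
By Plancherel's theorem and \eqref{flat}, $|Sh|_I\lesssim\delta|h|_I+\|\hat h\|_{L^2(|t|>k_0)}$. An integration by parts, together with $\|h\|_{\infty}^2\lesssim|h|_I^2+|h|_I|h'|_I$, gives
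\[\|\hat h\|_{L^2(|t|>k_0)}\lesssim k_0^{-1/2}\|h\|_\infty+k_0^{-1}|h'|_I\lesssim\ell^{-1}|h|_I+\ell k_0^{-1}|h'|_I .\]
This proves \eqref{S_est}.

Next let $g_1(s)=\min\big(1,\ell^{10}(1-|s|)\big)g(s)$. This function is odd and parallel to $p$, so $\Pi_pg_1=g_1$. Its extension by zero lies in $H^1(\R)$, with $|g_1-g|_I\lesssim\ell^{-5}$ and $|g_1'|_I\lesssim\ell^5$. By \eqref{S_est}, $|Sg_1|_I\lesssim\delta$. Differentiating \eqref{Ssplit} and using \eqref{flat}, we find $|(Sg_1)'|_I\lesssim\ell^5+\rho^{-1}\lesssim\kappa_*\ell^{10}$. A second application of \eqref{S_est} gives $|S^2g_1|_I\lesssim\delta^2$. Take $\tilde g=g_1+Sg_1$, for which $(1-S)\tilde g=g_1-S^2g_1$.
\end{proof}

The operator $T_{z_0}GT_z^*R$ can have norm of order one when the two fibers pass close to each other. On average over $z$, it is much smaller.

\begin{lemma}\label{pair}
For every fiber $z_0$ and every $u\in H$,
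\[\int|T_{z_0}GT_z^*RT_zu|_I^2\,d\lambda(z)\lesssim\delta^2\int|T_zu|_I^2\,d\lambda(z)+\ell^{-18}\|u\|^2 .\]
\end{lemma}
\begin{proof}
By \eqref{flat}, the contribution of $G^\flat$ is bounded by the first term. Let $\mathcal O$ be the $3\rho$-neighborhood of the centerline of $z_0$, and write $z=(x,q)$. The function $M_{z_0}G^\sharp M_z^*h$ depends only on the values $h(s)$ for which $x+sq\in\mathcal O$. Since $[1]\lesssim\ell$ and $|R|\lesssim1/\ell$, the contribution of $G^\sharp$ is at most a constant times
\[\int\!\!\int_I1_{\mathcal O}(x+sq)\,|T_zu(s)|^2\,ds\,d\lambda\lesssim\int\!\!\int_I1_{\mathcal O}(x+sq)\Big(|M_zu(s)|^2+\int_I|M_zu(s')|^2ds'\Big)ds\,d\lambda .\]
For fixed $q,s,s'$, the value $M_zu(s')$ is an average of $u(x+sq+c)$ over shifts $c$ that do not depend on $x$. Integrating first in $x$, and using Lemma \ref{tube} and \eqref{sizes}, we bound the right side by a constant times
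\[n\sup_c\int_{\mathcal O+c}|u|^2\lesssim n\rho^2\ell\,\|u\|^2\le\ell^{-18}\|u\|^2 .\qedhere\]
\end{proof}

To apply Lemma \ref{lift}, we also need the velocity gradient inside a fiber.

\begin{lemma}\label{inside}
For all fibers $z_0$ and $z=(x,p)$, and all $h\in L^2(I)$,
\begin{equation}\label{inside_est}
\|\nabla GT_z^*h\|^2_{L^2(\Sigma_{z_0})}\lesssim(\log\ell)\,|h|_I^2,\qquad\|\nabla GT_z^*(sp)\|^2_{L^2(\Sigma_z)}\lesssim\ell^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $d=\eps\ell$. We have $|Z_dF|^2\lesssim|\zeta_d|*|F|^2$ and $|\zeta_d|*1_{\Sigma_{z_0}}\lesssim(\eps/d)^2$. Hence every $v\in H$ satisfies
\begin{equation}\label{bern}
\|\nabla v\|^2_{L^2(\Sigma_{z_0})}\lesssim\ell^{-2}\|v\|^2+\|(1-Z_d)v\|^2 .
\end{equation}
Take $v=GT_z^*h$. Since $|1-\hat\zeta(dk)|^2\lesssim b_{1/d,\infty}(k)$, the first estimate follows from Lemma \ref{trace}.

For the second, let $h(s)=sp$ and write $GT_z^*h=T_z^*h-GAT_z^*h$. The symbol of $(1-Z_d)GA$ is $O(d^2\kappa^2)=O(\eps^\alpha\ell^2)$, so \eqref{bern} gives the required bound for $GAT_z^*h$. To treat $T_z^*h$, let $h_1(s)=\min(1,\eps^{-1/2}(1-|s|))\,sp$. Then $\Pi_ph_1=h_1$ and $\|T_z^*(h-h_1)\|^2\lesssim\ell\eps^{1/2}$.

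It remains to bound $\nabla T_z^*h_1$ at a point $x+s_0p+y$ of $\Sigma_z$. By scaling, the gradients of the periodic and free-space Stokeslets differ by $O(L^{-2})$ in the ball of radius $4$. We may therefore use the free-space Stokeslet, at the cost of an error $O(1)$. A constant axial force on an infinite circular cylinder produces no velocity gradient inside it, because the logarithmic potential of a uniform circle is constant in the disk. So we may replace $h_1(s)$ by $h_1(s)-h_1(s_0)$ for all $s\in\R$. Let $\tau(\theta)\le2\eps$ be the distance from $y$ to the point at angle $\theta$ on the circle of radius $\eps$. We obtain
\[|\nabla T_z^*h_1|\lesssim1+\int_0^{2\pi}\!\!\int_\R\frac{\min(1,\eps^{-1/2}|s-s_0|)}{(s-s_0)^2+\tau(\theta)^2}\,ds\,d\theta\lesssim\eps^{-1/2}\int_0^{2\pi}|\log\tau(\theta)|\,d\theta=2\pi\eps^{-1/2}\ell .\]
Thus $\|\nabla T_z^*h_1\|_{L^2(\Sigma_z)}^2\lesssim\eps\ell^2$, which completes the proof.
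\end{proof}

\subsection{The slender body approximation}
We recall some facts about Poisson processes \cite{LP,Last}. Write $\eta\pm z$ for the addition or removal of a point. For functionals $\Phi(\eta)$ and $F_z(\eta)$ with values in a Hilbert space, define the difference operator and the Kabanov--Skorokhod integral by
\[D_z\Phi=\Phi(\eta+z)-\Phi(\eta),\qquad\I(F)=\sum_{z\in\eta}F_z(\eta-z)-\int F_z(\eta)\,d\lambda(z).\]
In any sum over fibers $z$ of $\eta$, a functional $X_z$ will be evaluated at $\eta-z$, as it is here. The Mecke formula then reads
\begin{equation}\label{mecke}
\EE\sum_{z\in\eta}X_z=N\Av X_z,\qquad\text{where }\Av X_z:=\frac1N\int\EE X_z(\eta)\,d\lambda(z).
\end{equation}
Square integrable functionals decompose into orthogonal chaoses of order $m\ge0$. The chaos of order $0$ consists of the constants, and the component of $\Phi$ of order $1$ is $\I(z\mapsto\EE D_z\Phi)$. If each $F_z$ has order $m$, then $\I(F)$ has order $m+1$, and
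\begin{equation}\label{P1}
\EE\|\I(F)\|^2\le(m+1)\int\EE\|F_z\|^2d\lambda,\qquad D_z\I(F)=F_z+\I(D_zF).
\end{equation}
If $\Phi$ has order $m\ge1$, then $D_z\Phi$ has order $m-1$, and
\begin{equation}\label{P2}
\int\EE\|D_z\Phi\|^2d\lambda=m\,\EE\|\Phi\|^2,\qquad\EE\langle\Phi,\I(F)\rangle=\int\EE\langle D_z\Phi,F_z\rangle\,d\lambda .
\end{equation}
The vector-valued statements follow from the scalar ones by expanding in a basis. Deterministic bounded operators commute with $\I$ and $D_z$. The chaos kernels below are bounded and $\lambda$ is finite, so all the integrals exist.

Define, recursively for $m=1,2,3$,
\begin{equation}\label{ansatz}
F_z^0=R_p\tilde g_p,\qquad\Phi_m=G\,\I\big(z\mapsto T_z^*F_z^{m-1}\big),\qquad F_z^m=-R_pT_z\Phi_m .
\end{equation}
Both $\Phi_m$ and $F_z^m$ have order $m$. We set
\begin{equation}\label{forces}
\Phi=\Phi_1+\Phi_2+\Phi_3,\qquad f_z=\sum_{m=0}^3F_z^m=R_p(\tilde g_p-T_z\Phi),\qquad\Psi=\I\big(z\mapsto T_z^*F_z^3\big).
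\end{equation}
Let $u^\SB$ and $\mathcal J$ be given by \eqref{uSB} with these forces. Each fiber thus responds, through the local drag law, to the field $\Phi$ computed in its absence.

\begin{proposition}\label{size}
We have $u^\SB=\Phi+\Psi$ and $\EE\|\Psi\|^2\lesssim N\ell^{-4}$. Moreover, $\Av|F_z^m|_I^2\lesssim\ell^{-2-m}$ for $0\le m\le3$, and for $1\le m\le3$,
\begin{equation}\label{size_est}
\EE\|\Phi_m\|^2\lesssim N\ell^{-m},\qquad\EE\langle\Phi_m,A\Phi_m\rangle\lesssim N\ell^{-1-m},\qquad\Av|T_z\Phi_m|_I^2\lesssim\ell^{-m}.
\end{equation}
\end{proposition}
\begin{proof}
The field $\int T_z^*F_z^0\,d\lambda$ is translation invariant and has mean zero, so it vanishes. Therefore $\int T_z^*f_z\,d\lambda=-A\Phi$, and
\[u^\SB=\I(T^*f)-A\Phi=(1+A)\Phi+\Psi-A\Phi=\Phi+\Psi .\]
Clearly $|F_z^0|_I\lesssim1/\ell$. Suppose that $\Av|F_z^{m-1}|_I^2\lesssim\ell^{-1-m}$. Then \eqref{P1} and \eqref{gain} give the first two bounds in \eqref{size_est}. The third follows because $\int|T_zu|_I^2d\lambda\lesssim\ell\langle u,Au\rangle$, and it implies $\Av|F_z^m|_I^2\lesssim\ell^{-2-m}$. This closes the induction. The bound on $\Psi$ follows from \eqref{P1} and \eqref{gain} in the same way.
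\end{proof}

\subsection{Velocity residual}
The failure of $Ey+\Phi$ to be rigid in a fiber is measured by the two quantities
\[r_z=T_z\Phi(\eta+z)-g_p,\qquad e_z=\|\nabla\Phi(\eta+z)\|^2_{L^2(\Sigma_z)} .\]
The first is the residual in the averaged condition \eqref{constraint}. The second controls the deformation of cross sections, and corresponds to the non-conforming residual of \cite{MOS}.

By \eqref{P1}, for $m=0,1,2$,
\begin{equation}\label{DPhi}
D_z\Phi_{m+1}=GT_z^*F_z^m+Y_z^m,\qquad Y_z^m=\I\big(z'\mapsto GT_{z'}^*D_zF_{z'}^m\big),
\end{equation}
and $Y_z^0=0$. The field $Y_z^m$ is the fluctuating response of the other fibers to the fiber $z$.

\begin{proposition}\label{residual}
For $m=1,2$,
\begin{equation}\label{SY}
\Av|ST_z\Phi_m|_I^2+\Av|T_zY_z^m|_I^2\lesssim\delta^2/\ell .
\end{equation}
Furthermore,
\begin{equation}\label{res_est}
\Av\big(|r_z|_I^2+e_z\big)\lesssim\delta^2/\ell .
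\end{equation}
\end{proposition}
\begin{proof}
For $u\in H$, Jensen's inequality gives $\int|(T_zu)'|_I^2d\lambda\lesssim n\|u\|^2\le\ell\kappa_*^2\|u\|^2$. The bound on $ST_z\Phi_m$ therefore follows from \eqref{S_est} and \eqref{size_est}. Since $D_zF_{z'}^m=-RT_{z'}D_z\Phi_m$, we may use \eqref{P1} and Lemma \ref{pair} to get
\[\EE|T_zY_z^m|_I^2\lesssim\delta^2\int\EE|D_zT_{z'}\Phi_m|_I^2\,d\lambda(z')+\ell^{-18}\,\EE\|D_z\Phi_m\|^2 .\]
Integrating in $z$ with \eqref{P2}, and using \eqref{size_est}, completes the proof of \eqref{SY}.

By \eqref{DPhi},
\begin{equation}\label{Phiplus}
\Phi(\eta+z)=\Phi+GT_z^*R\big(\tilde g-T_z\Phi_1-T_z\Phi_2\big)+Y_z^1+Y_z^2 .
\end{equation}
We apply $T_z$ and recall that $T_zGT_z^*R=1-S$. The terms $T_z\Phi_1$ and $T_z\Phi_2$ cancel, leaving
\[r_z=\big((1-S)\tilde g-g\big)+T_z\Phi_3+ST_z(\Phi_1+\Phi_2)+T_z(Y_z^1+Y_z^2).\]
By \eqref{gtilde}, \eqref{size_est} and \eqref{SY}, we conclude that $\Av|r_z|_I^2\lesssim\delta^4+\ell^{-3}+\delta^2/\ell\lesssim\delta^2/\ell$.

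For $e_z$ we estimate the terms of \eqref{Phiplus} in turn. Since $\int1_{\Sigma_z}(y)\,d\lambda(z)=\phi$ for every $y$,
\[\Av\|\nabla\Phi\|^2_{L^2(\Sigma_z)}=\phi N^{-1}\EE\|\Phi\|^2\lesssim\eps^\alpha .\]
The force $Rg$ is $sp$ times a scalar of size $O(1/\ell)$. By the second bound in \eqref{inside_est}, $GT_z^*Rg$ contributes $O(\ell^{-3})$. The remaining force $R(\tilde g-g)+F_z^1+F_z^2$ has mean square $O(\ell^{-3})$. By the first bound in \eqref{inside_est}, it contributes $O(\ell^{-3}\log\ell)$. Finally, \eqref{P1}, \eqref{inside_est} and \eqref{P2} give
\[\Av\|\nabla Y_z^m\|^2_{L^2(\Sigma_z)}\lesssim\frac{\log\ell}N\iint\EE|D_zF_{z'}^m|_I^2\,d\lambda(z)\,d\lambda(z')\lesssim\ell^{-2-m}\log\ell,\qquad m=1,2 .\]
Each of these contributions is $O(\delta^2/\ell)$.
\end{proof}

\subsection{Force residual and dissipation}
The forces on fibers of $\eta\setminus\omega$ have no counterpart in the true problem. They are controlled by the next proposition, in which $\deg z$ is the number of fibers of $\eta\cup\eta'$ in contact with $z$. Note that $\deg z\ge1$ for $z\in\eta\setminus\omega_0$.

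\begin{proposition}\label{force_res}
We have $\ \EE\sum_{z\in\eta}(\deg z)\,|f_z|_I^2\lesssim N\ell^{-3}$.
\end{proposition}
\begin{proof}
By independence, contacts with $\eta'$ contribute at most $\cc N\Av|f_z|_I^2\lesssim N\ell^{-6}$. Applying the Mecke formula twice, we see that contacts with $\eta$ contribute
\[\iint_{z'\sim z}\EE|f_z+D_{z'}f_z|_I^2\,d\lambda(z')\,d\lambda(z)\le2\cc N\Av|f_z|_I^2+2N\sum_{m=1}^3m\Av|F_z^m|_I^2 ,\]
where we used \eqref{P2}. Proposition \ref{size} finishes the proof.
\end{proof}

It remains to compute the mean of $\mathcal J$. Put
\[\Lambda_p^L=3\pi\big(sp,\,T_zGT_z^*(sp)\big).\]
Then $(sp,S(sp))=\frac23(1-\Lambda_p^L/\Lambda)$, so \eqref{S_est} gives
\begin{equation}\label{LambdaL}
|\Lambda_p^L-\Lambda|\lesssim\log\ell .
\end{equation}

\begin{proposition}\label{dissipation}
We have
\[\EE\mathcal J=\frac{4\pi N}3\int\frac{(p\cdot Ep)^2}{\Lambda_p^L}\,d\nu(p)+O(N\delta^2/\ell).\]
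\end{proposition}
\begin{proof}
By \eqref{mecke}, the orthogonality of the chaoses, and Proposition \ref{size},
\[\EE\mathcal J=2N\Av(F_z^0,g)-\EE\|\Phi_1\|^2-\EE\|\Phi_2\|^2+O(N\ell^{-3}).\]
Since $(1+A)\Phi_m=\I(T^*F^{m-1})$, the second identity in \eqref{P2} gives
\[\EE\|\Phi_m\|^2+\EE\langle\Phi_m,A\Phi_m\rangle=N\Av\big(T_zD_z\Phi_m,F_z^{m-1}\big).\]
For $m=1$ this reads
\[\EE\|\Phi_1\|^2=N\Av(F_z^0,T_zGT_z^*F_z^0)-\EE\langle\Phi_1,A\Phi_1\rangle .\]
For $m=2$ we have $T_zD_z\Phi_2=-T_z\Phi_1+ST_z\Phi_1+T_zY_z^1$ and $F_z^1=-RT_z\Phi_1$. Using \eqref{SY} and Proposition \ref{size}, we get
\[\EE\|\Phi_2\|^2=\EE\langle\Phi_1,A\Phi_1\rangle+O(N\delta\ell^{-2}).\]
The two terms $\EE\langle\Phi_1,A\Phi_1\rangle$ cancel. Either one alone would be large enough to change the constant in \eqref{SF_est}. We are left with
\[N^{-1}\EE\mathcal J=\Av\big[2(F_z^0,g)-(F_z^0,T_zGT_z^*F_z^0)\big]+O(\delta^2/\ell).\]
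Write $F_z^0=Rg+h$, where $|h|_I\lesssim\delta/\ell$ by \eqref{gtilde}. The terms in the bracket that involve $h$ are $2(h,Sg)-(h,T_zGT_z^*h)=O(\delta^2/\ell)$. The others equal
\[\frac{4\pi}3(p\cdot Ep)^2\Big(\frac2\Lambda-\frac{\Lambda_p^L}{\Lambda^2}\Big)=\frac{4\pi}3(p\cdot Ep)^2\Big(\frac1{\Lambda_p^L}-\frac{(\Lambda-\Lambda_p^L)^2}{\Lambda^2\Lambda_p^L}\Big).\]
The last fraction is $O(\delta^2/\ell)$ by \eqref{LambdaL}.
\end{proof}

\section{Error estimates}\label{sec_err}
We use the identity \eqref{identity} twice. Applied to a corrected version of $\Phi$, it bounds the true dissipation from above. Applied to $u_{\omega_0}$, it bounds the dissipation from below.

\subsection{Construction of an admissible flow}
For each $z\in\omega$, let $w_z$ be the field that Lemma \ref{lift} assigns to $v(y)=\Phi(\eta)(y)+E(y-x)$. Put $w=\sum_{z\in\omega}w_z$. The sets $\Sigma_z^+$, $z\in\omega$, are disjoint, so $\Phi-w\in\A(\omega)$. By \eqref{lift_est}, \eqref{mecke} and \eqref{res_est},
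\begin{equation}\label{w_est}
\EE\big(\eps^{-2}\|w\|_{L^2}^2+\|w\|^2\big)\lesssim\EE\sum_{z\in\eta}\big(|r_z|_I^2+e_z+\eps^2\big)\lesssim N\delta^2/\ell .
\end{equation}
Since $u_\omega$ has least norm in $\A(\omega)$, equations \eqref{identity} and \eqref{constraint} give
\begin{equation}\label{upper0}
\|u_\omega\|^2\le\|\Phi-w\|^2=\mathcal J+\|\Psi+w\|^2+2\sum_{z\in\eta\setminus\omega}(f_z,r_z)-2\sum_{z\in\eta\setminus\omega}(f_z,T_zw).
\end{equation}
We have $\EE\|\Psi+w\|^2\lesssim N\delta^2/\ell$. By Propositions \ref{residual} and \ref{force_res} and the Cauchy--Schwarz inequality, the first sum has mean $O(N\delta\ell^{-2})$.

In the second sum, $(f_z,T_zw)=(f_z,M_zw)$. The $L^1$ trace inequality on a disk of radius $\eps$ bounds $|M_zw(s)|$ by a constant times the integral of $\eps^{-1}(\eps^{-1}|w|+|\nabla w|)$ over the cross section at $s$. Therefore
\[\Big|\sum_{z\in\eta\setminus\omega}(f_z,T_zw)\Big|\lesssim\int_\T\Theta\,\big(\eps^{-1}|w|+|\nabla w|\big),\qquad\Theta(y)=\frac1\eps\sum_{z\in\eta\setminus\omega}1_{\Sigma_z}(y)\,\big|f_z\big((y-x)\cdot p\big)\big| .\]
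A point of $\Sigma_z$ belongs to at most $1+\deg z$ fibers of $\eta$, and $1+\deg z\le2\deg z$ for $z\in\eta\setminus\omega$. Hence $\|\Theta\|_{L^2}^2\lesssim\sum_{z\in\eta}(\deg z)|f_z|_I^2$. By Proposition \ref{force_res} and \eqref{w_est}, the second sum also has mean $O(N\delta\ell^{-2})$. We have shown that
\begin{equation}\label{upper}
\EE\|u_\omega\|^2\le\EE\mathcal J+O(N\delta^2/\ell).
\end{equation}
In particular, \eqref{mono} and Proposition \ref{dissipation} give $\EE\|u_{\omega_0}\|^2\lesssim N/\ell$.

\subsection{Comparison with the true solution}
For the lower bound, we need to know that $u_{\omega_0}$ is not large along the discarded fibers. It is not enough that these fibers are few. The suspension is far more viscous than the solvent, so a small fraction of deletions, arranged in layers, could lower the dissipation substantially. The next lemma uses the fact that the deletions are made at random locations.

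\begin{lemma}\label{discard}
We have $\ \EE\sum_{z\in\eta\setminus\omega_0}|T_zu_{\omega_0}-g_p|_I^2\lesssim N\ell^{-3}$, where $u_{\omega_0}$ is the same field in every term.
\end{lemma}
\begin{proof}
For a separated set $\tilde\omega$, let $X(z,\tilde\omega)=|T_zu_{\tilde\omega}-g_p|_I^2$. Regard $\eta\cup\eta'$ as a Poisson process of fibers with two colors. Each $z\in\eta\setminus\omega_0$ belongs to a connected component $\{z,z_1,\dots,z_j\}$ of its contact graph, with $j\ge1$. Removing this entire component does not change $\omega_0$. By the multivariate Mecke formula \cite[Theorem 4.4]{LP}, the expectation to be bounded equals
\[\sum_{j\ge1}\frac{2^j}{j!}\int1_{\{z,z_1,\dots,z_j\}\text{ connected}}\;\EE\Big[1_{z,z_1,\dots,z_j\text{ have no contact with }\eta\cup\eta'}\,X(z,\omega_0)\Big]\,d\lambda^{j+1}.\]
The factor $2^j$ counts the colors of $z_1,\dots,z_j$. In the inner indicator we keep only the condition on $z$. A connected graph on $j+1$ labeled vertices contains one of $(j+1)^{j-1}$ spanning trees, and integrating $z_1,\dots,z_j$ along a tree gives at most $\cc^j$. We obtain the bound
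\[\sum_{j\ge1}\frac{(j+1)^{j-1}(2\cc)^j}{j!}\int\EE\big[1_{z\text{ has no contact with }\eta\cup\eta'}X(z,\omega_0)\big]d\lambda(z)\lesssim\cc\;\EE\sum_{z\in\omega_0}X(z,\omega_0\setminus\{z\}),\]
where the last step is the Mecke formula again. By Lemma \ref{cavity} and \eqref{regime}, the right side is $O(\cc\,\ell^2\,\EE\|u_{\omega_0}\|^2)=O(N\ell^{-3})$.
\end{proof}

Take $u=u_{\omega_0}$ in \eqref{identity}. The terms with $z\in\omega_0$ vanish by \eqref{constraint}. The sum of the others has mean $O(N\ell^{-3})$, by Proposition \ref{force_res} and Lemma \ref{discard}. Together with \eqref{mono}, this gives
\[\EE\|u_\omega\|^2=\EE\mathcal J+\EE\|u_{\omega_0}-u^\SB\|^2+\EE\|u_\omega-u_{\omega_0}\|^2+O(N\ell^{-3}).\]
Comparing with \eqref{upper}, we arrive at the basic error estimate
\begin{equation}\label{main}
\big|\EE\|u_\omega\|^2-\EE\mathcal J\big|+\EE\|u_\omega-u^\SB\|^2\lesssim N\,\frac{(\log\ell)^2}{\ell^3}.
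\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_visc}]
By \eqref{main} and Proposition \ref{dissipation}, the bound in \eqref{visc_est} holds for each $L\ge100\kappa_*$, with $\Lambda_p^L$ in place of $\Lambda_p$. The Fourier transform of $s1_I(s)$ is $-2ij_1$, so \eqref{Mstar} gives
\[\Lambda_p^L=\frac{12\pi}{L^3}\sum_{k\ne0}j_1(k\cdot p)^2J_0(\eps|k\times p|)^2\,p\cdot\G(k)p .\]
This is a Riemann sum for \eqref{Lambdap}. The summand is continuous for $k\neq0$. It is bounded by a multiple of $(1+|k\cdot p|)^{-2}(1+\eps|k\times p|)^{-1}|k|^{-2}$, which is integrable and varies by a bounded factor on each nonzero lattice cell. Hence $\Lambda_p^L\to\Lambda_p$ for every $p$. The theorem follows from \eqref{LambdaL} and dominated convergence in $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_screen}]
The field $u^\SB$ is a function of $\eta$, and its component of order $1$ is $\Phi_1$. The component of order $1$ of $U-u^\SB$ is therefore $\I(z\mapsto\bar u_z-GT_z^*F_z^0)$. By the inequalities of Bessel and Jensen,
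\[\int\|\bar u_z-GT_z^*F_z^0\|^2d\lambda\le\EE\|U-u^\SB\|^2\le\EE\|u_\omega-u^\SB\|^2 .\]
Also $u_z^{\rm scr}=GT_z^*Rg$, and $\|GT_z^*(F_z^0-Rg)\|^2\lesssim\delta^2/\ell$ by \eqref{gain} and \eqref{gtilde}. Now apply \eqref{main}.
\end{proof}

\subsection{The semi-dilute limit}
\begin{proof}[Proof of Theorem \ref{thm_SF}]
In this limit $\kappa\to\infty$ and $\eps\kappa\to0$. Write $k=tp+\kappa re$, with $r>0$ and $e\perp p$ a unit vector, and let $\Gamma(t,r,e)=\kappa^2p\cdot\G(k)p$. With the measure $d\mathfrak m=\frac3\pi j_1(t)^2\,r\,dr\,de\,dt$, and using $\int_\R j_1^2=\pi/3$, we can write \eqref{Lambdap} as
\begin{equation}\label{Lsplit}
\Lambda_p=\int_1^\infty J_0(\eps\kappa r)^2\,\frac{dr}r+\int J_0(\eps\kappa r)^2\big(\Gamma-r^{-2}1_{r>1}\big)\,d\mathfrak m .
\end{equation}
The first integral is $\log\frac2{\eps\kappa}-\gamma+o(1)$. This follows from the classical formula $\int_0^\infty J_0(xr)^2\frac{r\,dr}{1+r^2}=I_0(x)K_0(x)$ and the elementary identity
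\begin{equation}\label{logint}
\int_0^\infty\Big(\frac1{r^2+c}-\frac{1_{r>1}}{r^2}\Big)r\,dr=-\frac12\log c,\qquad c>0,
\end{equation}
used with $c=1$.

We turn to the second integral. Fix $p$. For all but countably many $e$, the set $\{q\ne\pm p:q\cdot e=0\}$ is $\nu$-null. For such $e$, we have $|k\cdot q|\to\infty$ for $\nu$-almost every $q\ne\pm p$, while $k\cdot p=t$. Since $a_\parallel$ and $a_\perp$ tend to $1$ at infinity, $B(k)\to B_p(t)$. Also $P_k\to P_e$. Thus, $\mathfrak m$-almost everywhere,
\[\Gamma\to p\cdot\big(r^2+P_eB_p(t)|_{e^\perp}\big)^{-1}p .\]

For $r>1$ we use $|\G(k)-P_k/|k|^2|\le2\kappa^2/|k|^4$ and $p\cdot P_kp=\kappa^2r^2/|k|^2$. For $\kappa\ge1$ these give
\[|\Gamma-r^{-2}|\le\frac2{r^4}+\frac{2t^2}{r^2(r^2+t^2)},\]
and the right side is $\mathfrak m$-integrable on $\{r>1\}$.

For $r<1$ and $|t|>\kappa$ we have $0\le\Gamma\le1$. For $r<1$ and $|t|\le\kappa$ we use the estimates \eqref{Gbound}--\eqref{strip} of the appendix, with $\psi=j_1$. They show that for each $\sigma\in(0,1]$,
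\[0\le\Gamma\lesssim\sigma^{-1/2}r^{-7/4}+\Gamma_\sigma\quad\text{on }\{r<1\},\qquad\text{where }\Gamma_\sigma\ge0\text{ and }\int_{r<1}\Gamma_\sigma\,d\mathfrak m\lesssim\sigma^{1/2},\]
uniformly in $\eps$ and $p$. Since $r^{-7/4}$ is $\mathfrak m$-integrable on $\{r<1\}$, the functions $\Gamma$ are uniformly integrable there.

The second integral in \eqref{Lsplit} is therefore bounded uniformly in $p$, and we may pass to the limit in it. Applying \eqref{logint} to the eigenvalues of $P_eB_p(t)|_{e^\perp}$, we find
\[2\Lambda_p=\log\frac4{\eps^2\kappa^2}+C_\nu(p)+o(1)\]
for each $p$, where $C_\nu(p)$ and the remainder are bounded uniformly in $p$. By \eqref{scales}, $4/(\eps\kappa)^2=2\Lambda/\phi$ and $2\Lambda=\log(1/\phi)+O(\log\ell)$. Moreover, $\log(1/\phi)$ is comparable to $\ell$. Hence
\[2\Lambda_p=\log(1/\phi)+\log\log(1/\phi)+C_\nu(p)+o(1).\]
Inserting this in \eqref{visc_est}, and using dominated convergence in $p$, gives \eqref{SF_est}.

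If $\nu$ is uniform, then $B_p=\frac53\Id$. If $\nu$ is concentrated at $\pm p$, then $p$ is an eigenvector of $P_eB_p(t)|_{e^\perp}$ with eigenvalue $1-j_0(t)^2$. This gives \eqref{constants}.
\end{proof}

\appendix
\section{Appendix}
\subsection{Proof of Lemma \ref{gibbs}}\label{gibbs_pf}
We use a variant of the birth and death construction of \cite{FFG}. The equilibrium ensemble has conditional intensity at most $1$ with respect to $\lambda$, so it is stochastically dominated by the Poisson process \cite{GK}. We may thus take an equilibrium configuration $\omega'\subset\eta'$, with $\eta$ independent of both. Give each fiber of $\eta\cup\eta'$ an independent uniform time in $(0,1)$. Start from $\omega'$ and pass through the times in increasing order. Delete each fiber of $\omega'$ at its time, and insert each fiber of $\eta$ at its time unless it is in contact with a fiber then present. The final configuration $\omega$ is separated and satisfies \eqref{stirred}.

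To identify its law, divide $(0,1)$ into $m$ equal intervals. The equilibrium law with independent uniform times is preserved by the following step: delete the fibers whose times lie in the $j$th interval, and resample them from their conditional law given the others. That conditional law is a Poisson process of total mass $N/m$, restricted to fibers having no contact with the others, and conditioned to be separated. Omitting the conditioning changes it by $O(N^2/m^2)$ in total variation. Perform the steps $j=1,\dots,m$ without the conditioning, taking the new fibers from $\eta$. The result is $\omega$ unless some interval contains two of the times, which has probability $O(N^2/m)$. So the law of $\omega$ is within $O(N^2/m)$ of the equilibrium law. Let $m\to\infty$. \qed

\subsection{Proofs of the key inequalities}\label{ineq_pf}
\subsubsection{Trace inequalities}
We first bound the screened Stokeslet. Let $\mu(t)=\min(1,t^4)$. The number $2a_\perp(t)$ is the squared $L^2(I)$ distance from $e^{ist}$ to the affine functions, so it is positive for $t\ne0$. Also $a_\perp(t)\to1$ as $|t|\to\infty$, and $a_\perp(t)/t^4\to1/45$ as $t\to0$. Hence $a_\parallel\ge a_\perp\gtrsim\mu$. Since $J_0^2\ge1/2$ on $[0,1]$, \eqref{Bdef} and Jensen's inequality give
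\begin{equation}\label{Gbound}
|\G(k)|\lesssim\int\frac{d\nu(q)}{|k|^2+\kappa^2\mu(k\cdot q)},\qquad|k|\le1/\eps .
\end{equation}
By the weighted inequality of arithmetic and geometric means, for every $\sigma\in(0,1]$,
\begin{equation}\label{amgm}
\frac1{|k|^2+\kappa^2\mu(k\cdot q)}\le\frac{\mu(k\cdot q)^{-1/8}}{\kappa^{1/4}|k|^{7/4}}\le\frac{\sigma^{-1/2}+|k\cdot q|^{-1/2}1_{|k\cdot q|\le\sigma}}{\kappa^{1/4}|k|^{7/4}} .
\end{equation}
Write $k=tp+\xi$ with $\xi\perp p$. If $\kappa\ge1$ and $\|\psi\|_{L^2(\R)}+\|\psi\|_{\infty}\lesssim1$, then uniformly in $p$ and $q$,
\begin{equation}\label{strip}
\int_{|\xi|\le4\kappa}\frac{\psi(t)^2\,dk}{\kappa^{1/4}|k|^{7/4}}\lesssim1,\qquad\int_{|\xi|\le4\kappa}\psi(t)^2\,\frac{|k\cdot q|^{-1/2}1_{|k\cdot q|\le\sigma}}{\kappa^{1/4}|k|^{7/4}}\,dk\lesssim\sigma^{1/2}.
\end{equation}
The first bound follows from $|k|\ge|\xi|$. If $|p\cdot q|\ge1/2$, so does the second, on integrating first in $t$. If $|p\cdot q|<1/2$, choose coordinates $(\xi_1,\xi_2)$ in $p^\perp$ for which $k\cdot q=t\,p\cdot q+\xi_1|p\times q|$. The integral of $|k|^{-7/4}$ in $\xi_2$ is $O(|t|^{-3/4})$. The integral in $\xi_1$ then gives $O(\sigma^{1/2})$, and finally $\int\psi^2|t|^{-3/4}dt\lesssim1$.

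\begin{proof}[Proof of Lemma \ref{trace}]
By \eqref{Mstar}, the Cauchy--Schwarz inequality, and the bound $J_0(x)^2\lesssim(1+x)^{-1}$,
\begin{equation}\label{latticesum}
[b]\lesssim\sup_{p,\ |h|_I=1}\ \frac1{L^3}\sum_{k\ne0}\frac{b(k)}{|k|^2}\,\frac{|\hat h(k\cdot p)|^2}{1+\eps|k\times p|}.
\end{equation}
The right side is subadditive in $b$, so we may treat $1$, $b_{k_1,k_2}$ and $b_0$ separately. Let $\psi(t)=\sup_{|t'-t|\le1}|\hat h(t')|$. Since $h$ is supported in $[-1,1]$, we have $\|\hat h\|_{H^1(\R)}\lesssim1$, and so $\|\psi\|_{L^2}+\|\psi\|_\infty\lesssim1$. If $k'$ lies in the lattice cell centered at $k\ne0$, then $|k'-k|\le\sqrt3\pi/L\le\frac{\sqrt3}2|k|$. Thus $|k'|$ and $|k|$ are comparable, and $|\hat h(k\cdot p)|\le\psi(k'\cdot p)$.

For $b=1$ and $b=b_{k_1,k_2}$, the sum in \eqref{latticesum} is therefore at most a constant times
\[\int_\R\psi(t)^2\int_{p^\perp}\frac{b(k)}{|k|^2}\,\frac{d\xi}{1+\eps|\xi|}\,dt .\]
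For $b=1$ the inner integral is $O(\ell+\log_+(1/|t|))$, which gives $[1]\lesssim\ell$. For $b=b_{k_1,k_2}$ the function $b(k)/|k|^2$ decreases in $|k|$. The inner integral is then at most its value at $t=0$, which is $O\big(1+\log(\min(k_2,1/\eps)/k_1)\big)$.

For $b=b_0$, note that $\mu(k'\cdot q)\lesssim\mu(k\cdot q)+|k'-k|^4$, and that $\kappa^2|k'-k|^4\lesssim|k|^2$ because $L\ge100\kappa_*$. By \eqref{Gbound}, the sum in \eqref{latticesum} is at most a constant times
\[\sup_q\int_{|k|\le2\kappa_*}\frac{\psi(t)^2\,dk}{|k|^2+\kappa^2\mu(k\cdot q)} .\]
If $\kappa\le1$, then $\kappa_*\le\sqrt2$ and this is $O(1)$. If $\kappa\ge1$, then $2\kappa_*\le4\kappa$, and it is $O(1)$ by \eqref{amgm} and \eqref{strip} with $\sigma=1$.
\end{proof}

\subsubsection{Tube inequality}
\begin{proof}[Proof of Lemma \ref{tube}]
We use the radial argument from the trace inequality of \cite{MOS}. Take cylindrical coordinates $(r,\theta,s)$ about the segment. Let $v=\chi(r)u$, where $\chi$ is a fixed cutoff equal to $1$ for $r\le1/2$ and to $0$ for $r\ge1$. By the Cauchy--Schwarz inequality,
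\[|v(r,\theta,s)|^2\le\log(1/r)\int_0^1|\partial_rv(r',\theta,s)|^2\,r'dr' .\]
Integrating over $r<3\rho$ and $|s|<2$ gives $\int_{\mathcal O}|u|^2\lesssim\rho^2\ell\,\|u\|^2_{H^1(\{r<1,|s|<2\})}$. The last norm is $O(\|u\|)$, by the scale-invariant Sobolev inequality $\|u\|_{L^6(\T)}\lesssim\|u\|$ for mean-zero fields.
\end{proof}

\subsubsection{Local correction}
\begin{proof}[Proof of Lemma \ref{lift}]
Take $x=0$, and write points as $sp+y$ with $y\perp p$. Let $D$ be the disk $|y|<\eps$, and let $\bar v(s)$ be the mean of $v$ over $sp+D$. The Poincar\'e inequality with boundary mean, rescaled to $D$ and integrated in $s$, gives
\begin{equation}\label{poinc}
\eps^{-1}\|v-M_zv\|_{L^2(\Sigma_z)}\lesssim\|\nabla v\|_{L^2(\Sigma_z)} .
\end{equation}
Together with Jensen's inequality, this implies $|\bar v-M_zv|_I+\eps|\bar v'|_I\lesssim\|\nabla v\|_{L^2(\Sigma_z)}$. Write $(1-\Pi_p)M_zv=c_0+sc_1$ with $c_1\perp p$. Then $|c_1|\le\frac32\big|\int_IsM_zv\,ds\big|\lesssim\eps^{-1}\|\nabla v\|_{L^2(\Sigma_z)}$.

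Let $v_1$ be $v$ minus the rigid motion $c_0+(p\times c_1)\times(sp+y)$. Then $M_zv_1=T_zv$ and $\|\nabla v_1\|_{L^2(\Sigma_z)}\lesssim\|\nabla v\|_{L^2(\Sigma_z)}$. Applying \eqref{poinc} to $v_1$, we obtain
\[\eps^{-1}\|v_1\|_{L^2(\Sigma_z)}+\|\nabla v_1\|_{L^2(\Sigma_z)}\lesssim|T_zv|_I+\|\nabla v\|_{L^2(\Sigma_z)} .\]
It remains to extend $v_1$ to a divergence-free field in $H_0^1(\Sigma_z^+)$. We do so in three steps, each of which is linear and bounded, uniformly in $\eps$, in the norm $\eps^{-1}\|\cdot\|_{L^2}+\|\nabla\cdot\|_{L^2}$.

First, reflect $v_1$ across the ends and the lateral surface of $\Sigma_z$, and cut off at scale $\beta\eps$. This gives an extension $v_2\in H_0^1(\Sigma_z^+)$.

Second, we cancel the axial flux $\mathcal F(s)=\int_{p^\perp}v_2(sp+y)\cdot p\,dy$. It satisfies $\|\mathcal F\|_{L^2}\lesssim\eps\|v_2\|_{L^2}$ and $\|\mathcal F'\|_{L^2}\lesssim\eps\|\nabla v_2\|_{L^2}$. Fix a smooth function $\vartheta$ with integral one and compact support in $\{1<|y|<1+\beta\}$. Let $\chi(s)=\min(1,(1-|s|)_+/\eps)$, and put
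\[v_3=v_2-\chi(s)\,\mathcal F(s)\,\eps^{-2}\vartheta(y/\eps)\,p .\]
Then $v_3=v_1$ in $\Sigma_z$, and $v_3$ has zero flux through each plane $s=\text{const}$ with $|s|\le1-\eps$.

Third, cut $\Sigma_z^+\setminus\overline{\Sigma_z}$ into cells by equally spaced planes from $s=-1+\eps$ to $s=1-\eps$, with spacing between $\eps$ and $2\eps$. Since the fluxes vanish and $\dive v_3=0$ in $\Sigma_z$, the function $\dive v_3$ has mean zero on each cell. On a bounded connected Lipschitz domain, the divergence has a bounded linear right inverse from mean-zero $L^2$ functions to $H_0^1$ \cite[Theorem III.3.1]{Galdi}. After dilation by $1/\eps$, each end cell is congruent to one fixed domain of this kind. Each other cell is a fixed annular cylinder stretched axially by a factor in $[1,2]$. The bounds on the right inverses are therefore uniform. On each cell we subtract from $v_3$ the resulting $H_0^1$ field with divergence $\dive v_3$. What remains is the required field $w$.
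\end{proof}

\begin{thebibliography}{99}
\bibitem{Bat70} G.~K. Batchelor. Slender-body theory for particles of arbitrary cross-section in Stokes flow. \emph{J. Fluid Mech.}, 44:419--440, 1970.
\bibitem{Bat71} G.~K. Batchelor. The stress generated in a non-dilute suspension of elongated particles by pure straining motion. \emph{J. Fluid Mech.}, 46:813--829, 1971.
\bibitem{CET} G.~Cannizzaro, D.~Erhard, and F.~Toninelli. Weak coupling limit of the anisotropic KPZ equation. \emph{Duke Math. J.}, 172, 2023.
\bibitem{CGT} G.~Cannizzaro, M.~Gubinelli, and F.~Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. \emph{Comm. Math. Phys.}, 405, 2024.
\bibitem{DG21} M.~Duerinckx and A.~Gloria. Corrector equations in fluid mechanics: effective viscosity of colloidal suspensions. \emph{Arch. Ration. Mech. Anal.}, 239:1025--1060, 2021.
\bibitem{DGrev} M.~Duerinckx and A.~Gloria. Effective viscosity of semi-dilute suspensions. arXiv:2301.00165.
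\bibitem{DG23} M.~Duerinckx and A.~Gloria. \emph{On Einstein's effective viscosity formula}. Mem. Eur. Math. Soc., vol.~7, 2023.
\bibitem{FFG} P.~A. Ferrari, R.~Fern\'andez, and N.~L. Garcia. Perfect simulation for interacting point processes, loss networks and Ising models. \emph{Stochastic Process. Appl.}, 102:63--88, 2002.
\bibitem{Galdi} G.~P. Galdi. \emph{An introduction to the mathematical theory of the Navier--Stokes equations: steady-state problems}. Springer, second edition, 2011.
\bibitem{GK} H.-O. Georgii and T.~K\"uneth. Stochastic comparison of point random fields. \emph{J. Appl. Probab.}, 34:868--881, 1997.
\bibitem{GVHi} D.~G\'erard-Varet and M.~Hillairet. Analysis of the viscosity of dilute suspensions beyond Einstein's formula. \emph{Arch. Ration. Mech. Anal.}, 238:1349--1411, 2020.
\bibitem{GVHo} D.~G\'erard-Varet and R.~M. H\"ofer. Mild assumptions for the derivation of Einstein's effective viscosity formula. \emph{Comm. Partial Differential Equations}, 46:611--629, 2021.
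\bibitem{HH1} P.~Hadr\'e and R.~M. H\"ofer. Homogenization of the Stokes equations with slender bodies. arXiv:2610.31480.
\bibitem{HH2} P.~Hadr\'e and R.~M. H\"ofer. Homogenization of the Stokes equations in a domain perforated by a thin truss. arXiv:2610.32804.
\bibitem{HM} B.~M. Haines and A.~L. Mazzucato. A proof of Einstein's effective viscosity for a dilute suspension of spheres. \emph{SIAM J. Math. Anal.}, 44:2120--2145, 2012.
\bibitem{HW} M.~Hillairet and D.~Wu. Effective viscosity of a polydispersed suspension. \emph{J. Math. Pures Appl.}, 138:413--447, 2020.
\bibitem{HPS} R.~M. H\"ofer, C.~Prange, and F.~Sueur. Motion of several slender rigid filaments in a Stokes flow. \emph{J. \'Ec. polytech. Math.}, 9:327--380, 2022.
\bibitem{How} I.~D. Howells. Drag due to the motion of a Newtonian fluid through a sparse random array of small fixed rigid objects. \emph{J. Fluid Mech.}, 64:449--476, 1974.
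\bibitem{LQSY} C.~Landim, J.~Quastel, M.~Salmhofer, and H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.}, 244:455--481, 2004.
\bibitem{Last} G.~Last. Stochastic analysis for Poisson processes. In G.~Peccati and M.~Reitzner, editors, \emph{Stochastic analysis for Poisson point processes}, pages 1--36. Springer, 2016.
\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson process}. Cambridge University Press, 2017.
\bibitem{MS} M.~B. Mackaplow and E.~S.~G. Shaqfeh. A numerical study of the rheological properties of suspensions of rigid, non-Brownian fibres. \emph{J. Fluid Mech.}, 329:155--186, 1996.
\bibitem{MOS} Y.~Mori, L.~Ohm, and D.~Spirn. Theoretical justification and error analysis for slender body theory. \emph{Comm. Pure Appl. Math.}, 73:1245--1314, 2020. arXiv:1807.00178.
\bibitem{MOS2} Y.~Mori, L.~Ohm, and D.~Spirn. Theoretical justification and error analysis for slender body theory with free ends. \emph{Arch. Ration. Mech. Anal.}, 235:1905--1978, 2020.
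\bibitem{NS} B.~Niethammer and R.~Schubert. A local version of Einstein's formula for the effective viscosity of suspensions. \emph{SIAM J. Math. Anal.}, 52:2561--2591, 2020.
\bibitem{PS} W.~Prager and J.~L. Synge. Approximations in elasticity based on the concept of function space. \emph{Quart. Appl. Math.}, 5:241--269, 1947.
\bibitem{SF} E.~S.~G. Shaqfeh and G.~H. Fredrickson. The hydrodynamic stress in a suspension of rods. \emph{Phys. Fluids A}, 2:7--24, 1990.
\bibitem{SG} L.~Spielman and S.~L. Goren. Model for predicting pressure drop and filtration efficiency in fibrous media. \emph{Environ. Sci. Technol.}, 2:279--287, 1968.
\end{thebibliography}

\end{document}
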